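\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem*{rem*}{Remark}
\newtheorem*{conv*}{Convention}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\ev}{\mathrm{ev}}
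\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Hess}{Hess}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Quantum Cohomology Rings of Fine Quiver Moduli\\ are Tautologically Presented}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
H. Franzen proved that the Chow ring of a fine moduli space of an acyclic quiver is defined by the coefficients of one polynomial for each forbidden sub-dimension vector. We show that adding one explicit term to each of these polynomials gives a presentation of the big quantum cohomology ring, without any Fano hypothesis. We deduce that this ring is always generically semisimple.
\end{abstract}

\section*{Introduction}

Fine moduli spaces of representations of acyclic quivers \cite{King} form a large class of non-singular projective varieties. It contains the partial flag varieties of type A, many toric varieties, the Kronecker moduli spaces and spaces of point configurations. Their Chow rings can be read off from the stability condition. The Chern classes of the universal bundles are generators \cite{KW}. By the main theorem of Franzen \cite{Fr}, every sub-dimension vector $d'$ which stability forbids gives a polynomial $f^{d'}$ in the Chern roots, and the coefficients of these polynomials are defining relations. The Chow ring is the special fiber of a family of rings, the big quantum cohomology, which records the genus zero Gromov--Witten invariants. We extend Franzen's theorem to the whole family.

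On the classical side, Franzen and Reineke \cite{FR} have carried the presentation over to equivariant Chow rings of semi-stable and stable loci for arbitrary quivers. On the quantum side, explicit presentations are known for toric varieties \cite{Bat,Iri17} and, for the small quantum product, for Grassmannians \cite{Wit,ST}, for Fano quiver flag varieties \cite{GK} and for the six-dimensional Kronecker moduli space $N(3;2,3)$ \cite{Meng}.

The closest general results use abelianization. Gonz\'alez and Woodward \cite{GW} describe the quantum cohomology of a quotient by a reductive group through that of the quotient by a maximal torus, as Weyl invariants modulo the annihilator of a class given by the quantum Kirwan map. Zhang and Zhou \cite{ZZ} use abelianization to present the quasimap quantum cohomology of quotients of vector spaces. For monotone symplectic reductions, see also Pomerleano and Teleman \cite{PT}. What we add is a finite list of relations, in closed form and indexed by the forbidden sub-dimension vectors, for the Gromov--Witten product at every point of the big quantum cohomology.

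The polynomial $f^{d'}$ is a product over the arrows which lead from $d'$ to its complement $d-d'$. Let $g^{d'}$ be the product over the arrows which lead back. Our main result, Theorem \ref{main}, says that the big quantum cohomology is obtained on replacing $f^{d'}$ with
$$
 f^{d'} - (-1)^{\sum_i d'_i(d_i-d'_i)}\, q^{d-d'}\, e^{\partial_{d'}F}\, g^{d'}.
$$
Here $q$ stands for the Novikov variables, $F$ is a symmetric polynomial in the Chern roots whose coefficients are the deformation parameters, and $\partial_{d'}$ is a directional derivative. At $q=0$ this is Franzen's theorem. For the canonical stability condition, $F=0$ gives a polynomial presentation of the small quantum cohomology (Corollary \ref{fano}). That special case may be viewed as a tautological form of the descriptions in \cite{GW,ZZ}.

The explicit dependence on $F$ allows us to prove that the big quantum cohomology of every fine moduli space of an acyclic quiver is generically semisimple (Theorem \ref{ss}). This is the property which Dubrovin's conjecture \cite{Dub} relates to full exceptional collections. It is known for projective toric manifolds \cite{Iri07}, for $N(3;2,3)$ \cite{Meng} and for flag varieties \cite{LLYZ}. The parameter $F$ is needed here, since the small quantum cohomology of certain Kronecker moduli spaces is not generically semisimple \cite[Appendix]{BGLLRX}.

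The proof follows the pattern of Givental's derivation \cite{Giv98} of Batyrev's relations: the relations are limits of difference equations for a hypergeometric series. Divisors do not generate our rings, so we need the big $I$-function of Ciocan-Fontanine and Kim \cite{CK}. They conjectured that it lies on Givental's cone, and proved this when there is a torus action with isolated orbits of dimension zero and one. A counterpart in gauged Gromov--Witten theory appears in \cite{GW}. We prove the statement for all our moduli spaces in Proposition \ref{bigI}. To do so, we apply the theorems of Y. Zhou \cite{Zhou} and Webb \cite{Webb} on small $I$-functions to auxiliary projective bundles, and run the twisting argument of \cite{CG,CCIT} backwards. Differentiation then gives a ring homomorphism, just as for the quantum Kirwan map. Completeness of the relations follows from Franzen's theorem by the deformation argument of Siebert and Tian \cite{ST}.

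Section 1 fixes the notation and recalls the classical presentation. The quantum relations are introduced in Section 2. Section 3 contains the proofs of the presentation and of semisimplicity, and Section 4 works out examples.

\section{Quiver moduli and their rational curves}

\begin{conv*}
We work over $\CC$. Throughout, $Q$ is a connected acyclic quiver, $d$ is a dimension vector with all $d_i>0$, and $\theta:\Z^{Q_0}\to\Z$ is linear with $\theta(d)=0$. We assume that $d$ is $\theta$-coprime, i.e.\ $\theta(d')\neq0$ for all $0\le d'\le d$ other than $0$ and $d$, and that a stable representation of dimension vector $d$ exists.
\end{conv*}

A sub-dimension vector $d'\le d$ is \textbf{forbidden} if $\theta(d')<0$. A representation of dimension vector $d$ is stable if it has no sub-representation of forbidden dimension vector. Choose integers $a_i$ with $\sum_i a_id_i=1$ and put
$$
 R=\bigoplus_{\alpha:i\to j}\Hom(\CC^{d_i},\CC^{d_j}),\qquad
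 G=\Big\{g\in\prod_i \mathrm{GL}_{d_i}\ \Big|\ \prod_i(\det g_i)^{a_i}=1\Big\}.
$$
The group $G$ maps isomorphically onto $\prod_i\mathrm{GL}_{d_i}$ modulo scalars, and $\theta$ defines the character $\prod_i(\det g_i)^{\theta_i}$. It acts freely on the stable locus $R^\theta$, and the quotient $M=M^\theta(Q,d)$ is non-singular and projective \cite{King}. The representation $\CC^{d_i}$ of $G$ descends to the universal bundle $U_i$.

Let $\tilde Q_0=\{(i,\nu)\mid i\in Q_0,\ 1\le\nu\le d_i\}$ and $W=\prod_iS_{d_i}$. We impose the linear relation $l=\sum_{i,\nu}a_it_{i,\nu}$ from the outset, and set
$$
 C=\Q[t_{i,\nu}\mid (i,\nu)\in\tilde Q_0]/(l),\qquad A=C^W=\Q[x_{i,\nu}\mid (i,\nu)\in\tilde Q_0]/(l).
$$
Here $x_{i,\nu}$ is the $\nu$-th elementary symmetric function of $t_{i,1},\dots,t_{i,d_i}$. The $A$-module $C$ is free. The \textbf{coefficients} of an element of $C$ are its coordinates in a fixed homogeneous basis. The ideal which they generate is independent of the basis. For forbidden $d'$, put
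$$
 f^{d'}=\prod_{\alpha:i\to j}\ \prod_{\mu\le d'_i}\ \prod_{\nu>d'_j}(t_{j,\nu}-t_{i,\mu}),\qquad
 g^{d'}=\prod_{\alpha:i\to j}\ \prod_{\mu> d'_i}\ \prod_{\nu\le d'_j}(t_{j,\nu}-t_{i,\mu}).
$$

\begin{thm}[King--Walter \cite{KW}, Franzen \cite{Fr}]\label{classical}
The integral cohomology of $M$ is torsion free and agrees with the Chow ring. The homomorphism $\Phi:A\to H:=H^*(M,\Q)$ with $\Phi(x_{i,\nu})=c_\nu(U_i)$ is onto. Its kernel $\fa$ is generated by the coefficients of the $f^{d'}$ with $d'$ forbidden.
\end{thm}

Let $T\subseteq G$ be the diagonal torus. Its lattice of one-parameter subgroups is $N=\{\lambda\in\Z^{\tilde Q_0}\mid l(\lambda)=0\}$, which we identify with $\Z^{\tilde Q_0}/\Z\one$. Thus $C$ is the ring of polynomial functions on $N\otimes\Q$. We write $\partial_\lambda$ for the derivative in the direction $\lambda$.

The letter $\rho$ always runs through the weights $t_{j,\nu}-t_{i,\mu}$ of $R$, with multiplicities. These are the arrows of a covering quiver $\tilde Q$ with vertex set $\tilde Q_0$. A subset $Z\subseteq\tilde Q_0$ is called forbidden if the dimension vector counting its elements over each vertex of $Q$ is forbidden. A point of $R$ is $T$-stable if it is stable as a representation of $(\tilde Q,\one)$. Semi-stability and stability agree for $T$, too, and $T$ acts freely on its stable locus.

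Let $\fc\subseteq C$ be the ideal generated by all $wf^{d'}$ with $w\in W$ and $d'$ forbidden. These generators are the products of the arrows leaving a forbidden subset. As in \cite{ES,Fr}, put
$$
 \Delta=\prod_i\prod_{\mu<\nu}(t_{i,\nu}-t_{i,\mu}),\qquad p:C\to A,\quad p(h)=\Delta^{-1}\sum_{w\in W}\sign(w)\,wh .
$$
By \cite[Section 3]{Fr}, we have $p(\fc)\subseteq\fa$, and $C/\fc$ is the Chow ring of the quotient by $T$, so it is finite-dimensional. The $A$-bilinear form $p(hh')$ on $C$ is perfect, since modulo the invariants of positive degree it is the Poincar\'e pairing of the flag variety of $G$. Hence every coefficient of $h'\in C$ equals $p(hh')$ for an element $h$ of the dual basis.

For a forbidden subset $Z$ let $b_Z\in N$ be the class of $-\one_Z$, and let $N_+$ be the monoid generated by the $b_Z$. For $\lambda\in N$ put $[\lambda]=(\sum_\nu\lambda_{i,\nu})_i\in\Z^{Q_0}/\Z d$ and $\theta(\lambda)=\theta([\lambda])$. The image $\Sigma$ of $N_+$ is generated by the classes of $d-d'$ with $d'$ forbidden. As $\theta(b_Z)>0$, only finitely many elements of $N_+$ have a given value of $\theta$. Our \textbf{Novikov ring} is the complete local noetherian domain
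$$
 \Lambda=\Big\{\sum_{\beta\in\Sigma}c_\beta q^\beta\ \Big|\ c_\beta\in\Q\Big\}.
$$
``Modulo $q$'' means modulo its maximal ideal. We call $\lambda\in N$ \textbf{effective} if the sum of the weight spaces of $R$ with $\rho(\lambda)\ge0$ contains a $T$-stable point.

\begin{lem}\label{eff}
\begin{enumerate}
\item Every effective $\lambda$ lies in $N_+$.
\item If $\lambda$ is not effective, then $\prod_{\rho(\lambda)<0}\rho\in\fc$.
\item If $f:\PP^1\to M$ is a morphism with $f^*U_i\cong\bigoplus_\nu\OO(\lambda_{i,\nu})$, then $\lambda$ is effective.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $\min\lambda\le k<\max\lambda$ let $Z_k=\{(i,\nu)\mid\lambda_{i,\nu}\le k\}$. No arrow with $\rho(\lambda)\ge0$ leaves the complement of $Z_k$. This complement therefore supports a proper non-zero sub-representation of a stable representation of $\tilde Q$. So $Z_k$ is forbidden, and $\lambda=\sum_kb_{Z_k}$.

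(ii) A representation whose non-zero arrows are exactly those with $\rho(\lambda)\geq0$ is unstable. So there is a forbidden subset such that all arrows leaving it have $\rho(\lambda)<0$.

(iii) The $\rho$-component of the pulled back universal representation is a section of $\OO(\rho(\lambda))$, so it vanishes if $\rho(\lambda)<0$. Every fiber is stable for $G$, hence for $T$.
\end{proof}

By Theorem \ref{classical}, the map $\beta\mapsto(\int_\beta c_1(U_i))_i$ embeds $H_2(M,\Z)$ into $\Z^{Q_0}/\Z d$. By the lemma, classes of genus zero stable maps land in $\Sigma$. Thus $\Lambda$ is an extension of the usual genus zero Novikov ring of $M$.

\section{Tautological relations in the quantum cohomology of $M^\theta(Q,d)$}

\subsection{Background on Gromov--Witten theory}

A \textbf{coefficient ring} is a power series ring $B$ in finitely many variables over the Novikov ring. Let $\fm$ be its maximal ideal. For a $\Q$-vector space $V$, we denote the $\fm$-adic completions of $V\otimes B$, $V\otimes B[z]$ and $V\otimes B[z^{\pm1}]$ by $\hat V$, $\hat V\{z\}$ and $\hat V\{z^{\pm1}\}$. We state the next facts for $M$, although they hold for any non-singular projective variety.

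For $\tau\in\fm\hat H$, let $*_\tau$ be the quantum product on $\hat H$ at $\tau$. When $\tau$ is a linear combination of a basis of $H$ with indeterminate coefficients, this is the \textbf{big quantum cohomology}. When $\tau=0$, it is the small one. For $\bt\in\fm\hat H\{z\}$ put
\begin{equation}\label{J}
 J(\bt)=1+\frac{\bt(z)}{z}+\sum_{\beta,k}\frac{q^\beta}{k!}\,(\ev_0)_*\left(\frac{\prod_{j=1}^k\ev_j^*\bt(-\psi_j)}{z(z-\psi_0)}\cap[\Mbar_{0,k+1}(M,\beta)]^{\mathrm{vir}}\right),
\end{equation}
and let $\LL\subseteq\hat H\{z^{\pm1}\}$ be the set of all $J(\bt)$. This is Givental's cone, after changing the sign of $z$ and dividing by $z$. An element $\bff\equiv1$ modulo $\fm$ lies on $\LL$ if and only if
\begin{equation}\label{crit}
 \bff=J\big([z\bff-z]_+\big),
\end{equation}
where $[\ ]_+$ discards the negative powers of $z$. So lying on $\LL$ is preserved by local $\Lambda$-homomorphisms of coefficient rings, and it can be tested after an injective one.

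For $\tau\in\fm\hat H$ and $\gamma\in H$ put $S_\tau(\gamma)=z\partial_\gamma J(\tau)$, and extend $S_\tau$ linearly to $\hat H\{z^{\pm1}\}$. Then $S_\tau=\id+O(z^{-1})$, $S_\tau(1)=J(\tau)$, and $S_\tau\equiv e^{\tau/z}$ modulo $q$. For the following, see \cite[Theorem 1]{Giv04} and \cite[Section 3 and Appendix B]{CCIT}.

\begin{thm}[Givental]\label{cone}
We have $z\partial_\gamma S_\tau(\gamma')=S_\tau(\gamma*_\tau\gamma')$. The elements of $\LL$ are precisely the $S_\tau(P)$ with $\tau\in\fm\hat H$ and $P\in1+\fm\hat H\{z\}$.
\end{thm}

The pair $(\tau,P)$ is unique. Indeed, if two pairs with the same image agree modulo $\fm^k$, then $(\tau-\tau')/z+P-P'\equiv0$ modulo $\fm^{k+1}$, so they agree modulo $\fm^{k+1}$.

Let $E$ be a vector bundle on $M$, let $u$ be one of the variables of $B$, and write $c_u=\sum_ku^kc_k$. Let $\pi$ and $f$ be the universal curve and the universal stable map. Inserting $c_u(\ev_0^*E-R\pi_*f^*E)$ into every term of the sum in \eqref{J} defines a twisted function $J^E$ with image $\LL^E$. With the Bernoulli polynomials $B_m$, put
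$$
 w_j=\sum_{m\ge\max(0,2-j)}(-u)^{j+m-1}(j+m-2)!\,\frac{B_m(1)}{m!}\,z^{m-1},\qquad
 \omega(x)=\sum_{j\ge0}w_j\frac{x^j}{j!}.
$$
The generating function of the Bernoulli polynomials gives
\begin{equation}\label{gamma}
 \omega(x-z)-\omega(x)=\log(1+ux).
\end{equation}
We need the genus zero quantum Riemann--Roch theorem \cite{CG} for the class $c_u^{-1}$. Our normalization is that of \cite[Theorem 4.1]{CCIT}, with the sign of $z$ changed.

\begin{thm}[Coates--Givental]\label{qrr}
We have $\LL=\exp\big(\sum_jw_j\ch_j(E)\big)\cdot\LL^E$.
\end{thm}

Finally, for $m\in\Z$ and $\lambda\in N$ put
$$
 \Gamma_m(x)=\frac{\prod_{k\le0}(x+kz)}{\prod_{k\le m}(x+kz)},\qquad
 \epsilon(\lambda)=\prod_i\prod_{\mu<\nu}(-1)^{\lambda_{i,\nu}-\lambda_{i,\mu}}.
$$
The sign $\epsilon$ is multiplicative and $W$-invariant. Our notation makes sense for a representation of any connected reductive group. In that generality, $\Delta$ is the product of the positive roots, $\epsilon(\lambda)$ is the parity of their sum on $\lambda$, and $[\lambda]$ is the restriction of $\lambda$ to the characters of the group.

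\begin{thm}[Y. Zhou, Webb]\label{mirror}
Let a connected reductive group act linearly on a vector space with weights $\rho$, and fix a character. Suppose that, for the group and for a maximal torus, the semi-stable locus is non-empty, equals the stable locus and is acted on freely. Suppose that the quotient $Y$ is projective. Then
$$
 \frac1{\Delta(t)}\sum_{\lambda\ \mathrm{effective}}\epsilon(\lambda)\,q^{[\lambda]}\,\Delta(t+\lambda z)\prod_\rho\Gamma_{\rho(\lambda)}(\rho)
$$
lies on the cone of $Y$.
\end{thm}

Here the sum is expanded in $z^{-1}$. It is anti-invariant, so the quotient by $\Delta(t)$ has invariant polynomials as coefficients, and these define classes on $Y$. The series is the quasimap $I$-function of $Y$ by \cite[Theorem 1.1.1]{Webb} together with \cite[Theorem 5.4]{CCK}. It lies on the cone by \cite[Theorem 1.12.2]{Zhou}, applied to $0^+$-stable quasimaps with $\bt=0$.

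\subsection{Quantum forbidden polynomials}

Fix $\phi_1,\dots,\phi_n\in A$, where $n\ge0$. Let $B=\Lambda[[s_1,\dots,s_n]]$ and
$$
 F=s_1\phi_1+\dots+s_n\phi_n .
$$
Our basis of $C$ over $A$ is also a basis of $\hat C$ over $\hat A$. For $b\in N_+$ define
$$
 r_b=\prod_{\rho(b)>0}\rho^{\rho(b)}-\epsilon(b)\,q^{[b]}\,e^{\partial_bF}\prod_{\rho(b)<0}\rho^{-\rho(b)}\ \in\hat C .
$$
Given a forbidden $d'$, take $b=b_Z$ for $Z=\{(i,\nu)\mid\nu\le d_i'\}$ and write $\partial_{d'}=\partial_b$. Explicitly, $\partial_{d'}t_{i,\nu}$ equals $\sum_ja_jd'_j-1$ for $\nu\le d'_i$, and $\sum_ja_jd'_j$ otherwise. Then $r_b$ becomes
$$
 f_F^{d'}:=f^{d'}-(-1)^{\sum_id'_i(d_i-d'_i)}\,q^{d-d'}\,e^{\partial_{d'}F}\,g^{d'}.
$$

\begin{defn*}
We call $f_F^{d'}$ the \textbf{quantum forbidden polynomial} of $d'$. Its coefficients in $\hat A$ are the \textbf{quantum tautological relations} for $d'$.
\end{defn*}

\subsection{The relations as limits of difference equations}

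For $\lambda\in N$ let $\tilde I_\lambda=\prod_\rho\Gamma_{\rho(\lambda)}(\rho)\in(C/\fc)[z^{\pm1}]$. Since $x$ divides $\Gamma_m(x)$ for $m<0$, Lemma \ref{eff} shows that $\tilde I_\lambda=0$ unless $\lambda$ is effective, in which case $\lambda\in N_+$. Over any coefficient ring, we can therefore define for $h\in\hat C\{z^{\pm1}\}$ and $g\in\hat A\{z^{\pm1}\}$
$$
 \tilde I[h]=\sum_{\lambda\in N}\epsilon(\lambda)\,q^{[\lambda]}\,h(t+\lambda z)\,\tilde I_\lambda,\qquad
 I[g]=\frac1{\sharp W}\,\Phi p\big(\tilde I[\Delta g]\big)\in\hat H\{z^{\pm1}\}.
$$
The second definition uses $p(\fc)\subseteq\fa$. Both maps are continuous and $B[z^{\pm1}]$-linear, and $\tilde I$ is $W$-equivariant. The series of Theorem \ref{mirror} for $M$ is $I[1]$, and $I[e^{F/z}]$ is the big $I$-function of \cite{CK,Webb}.

\begin{prop}\label{diff}
Let $b\in N_+$ and $h\in C$. There is $g\in\hat A\{z\}$ with $g|_{z=0}=p(hr_b)$ and $I[ge^{F/z}]=0$.
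\end{prop}

\begin{proof}
Put $\Pi_b=\prod_{\rho(b)>0}\prod_{k=0}^{\rho(b)-1}(\rho-kz)$, and define $\Pi_{-b}$ likewise. From $(x+mz)\Gamma_m(x)=\Gamma_{m-1}(x)$ we get, for all $\lambda\in N$,
$$
 \Pi_b(t+\lambda z)\,\tilde I_\lambda=\prod_\rho\Gamma_{\min\{\rho(\lambda),\rho(\lambda-b)\}}(\rho)=\Pi_{-b}\big(t+(\lambda-b)z\big)\,\tilde I_{\lambda-b}.
$$
Multiply by $\epsilon(\lambda)q^{[\lambda]}(he^{F/z})(t+\lambda z)$, sum over $\lambda$, and shift the index on the right by $b$. This gives $\tilde I[h'e^{F/z}]=0$ for
$$
 h'=h\,\Pi_b-\epsilon(b)\,q^{[b]}\,h(t+bz)\,e^{(F(t+bz)-F(t))/z}\,\Pi_{-b}\ \in\hat C\{z\}.
$$
As $F$ is invariant and $\tilde I$ is equivariant, anti-symmetrizing yields $\tilde I[\Delta\,p(h')e^{F/z}]=0$. Since $h'|_{z=0}=hr_b$, we can take $g=p(h')$.
\end{proof}

\section{The quantum cohomology of $M^\theta(Q,d)$ is tautologically presented}

Keep $\phi_k$, $B$ and $F$ as above. Fix a set of forbidden sub-dimension vectors whose classical relations generate $\fa$, for instance the set of all of them. Let $\fa_F\subseteq\hat A$ be the ideal generated by their quantum tautological relations.

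\begin{thm}\label{main}
There are an element $\tau\in\fm\hat H$ and a homomorphism of $B$-algebras $\Phi_F:\hat A\to(\hat H,*_\tau)$ which induces an isomorphism
$$
 \hat A/\fa_F\ \cong\ (\hat H,*_\tau).
$$
They satisfy $\Phi_F(\phi_k)=\partial\tau/\partial s_k$, and modulo $q$ we have $\Phi_F\equiv\Phi$ and $\tau\equiv\sum_ks_k\Phi(\phi_k)$.

In particular, if the $\Phi(\phi_k)$ form a basis of $H$, then $s\mapsto\tau$ is an invertible formal change of coordinates over $\Lambda$, and $\hat A/\fa_F$ is the big quantum cohomology ring of $M$.
\end{thm}

We first place the big $I$-function on the cone, and then differentiate it.

\subsection{The big $I$-function}

Call a representation $E$ of $G$ \textbf{negative} if $\sigma(b_Z)<0$ for all weights $\sigma$ of $E$ and all forbidden subsets $Z$. Any representation becomes negative after twisting with a high power of the character $-\theta$. We write $E$ also for the associated bundle on $M$, and put $\ch_j(E)=\sum_\sigma\sigma^j/j!\in A^j$.

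\begin{lem}\label{twist}
If $E$ is negative, then $I\big[\exp\sum_jw_j\ch_j(E)\big]$ lies on $\LL$ over $\Lambda[[u]]$.
\end{lem}

\begin{proof}
Fix $m\ge1$. Let $G\times(\CC^\times)^2$ act on $R\oplus\CC^{m+1}\oplus E\oplus\CC$ with weights
$$
 \rho,\qquad \chi,\qquad \sigma-\chi+\zeta,\qquad\zeta
$$
on the four summands, where $\chi,\zeta$ are the standard characters of $(\CC^\times)^2$. We claim that for the character $\theta+\chi+\zeta$, the stable and the semi-stable locus of $T\times(\CC^\times)^2$ both consist of the points $(v,y,e,c)$ with $v$ stable for $T$, $y\ne0$ and $(e,c)\ne0$.

Suppose that a one-parameter subgroup $(\lambda,m_1,m_2)$ has a limit at such a point. Then $\lambda$ is effective and $m_1\geq0$. Moreover $m_2\ge0$ if $c\neq0$, while $m_2\ge m_1-\sigma(\lambda)\ge0$ for some $\sigma$ if $e\ne0$. So the subgroup lies in $N_+\times\Z_{\ge0}^2$, and it pairs positively with the character unless it is trivial. Any other point is destabilized by some $(-b_Z,0,0)$, by $(0,-1,0)$ or by $(0,0,-1)$. The claim follows from King's numerical criterion \cite{King}.

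Intersecting the translates of this locus gives the same description for $G\times(\CC^\times)^2$, with $v\in R^\theta$. Both actions are free, so Theorem \ref{mirror} applies. The quotient is the projective bundle
$$
 Y=\PP\big(E\boxtimes\OO(-1)\oplus\OO\big)\to M\times\PP^m,
$$
and all curve classes involved lie in $\Sigma\times\Z_{\ge0}^2$. We set the two new Novikov variables equal to zero. Then we restrict equation \eqref{crit} for $Y$ to the section $Y_0=\{e=0\}\cong M\times\PP^m$, on which $\zeta=0$. With $\eta=-\chi$, the series of Theorem \ref{mirror} restricts to
$$
 I^\eta=\frac1{\sharp W}\,\Phi p\Big(\sum_{\lambda\in N_+}\epsilon(\lambda)\,q^{[\lambda]}\,\Delta(t+\lambda z)\,\tilde I_\lambda\prod_\sigma\ \prod_{\sigma(\lambda)<k\le0}(\eta+\sigma+kz)\Big).
$$

Consider a genus zero stable map to $Y$ of class $(\beta,0,0)$ with $\beta\neq0$. The line bundles given by $\chi$ and $\zeta$ have degree zero on every component. By Lemma \ref{eff}, $E$ splits into negative line bundles on every component which is not contracted. Hence the bundle with weights $\sigma-\chi+\zeta$ has no non-zero section on the curve. Since $Y_0$ is the zero scheme of a regular section of this bundle, every family of such maps factors through $Y_0$. Thus
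$$
 \Mbar_{0,k+1}\big(Y,(\beta,0,0)\big)=\Mbar_{0,k+1}(M,\beta)\times\PP^m .
$$
The two obstruction theories differ by the vector bundle $R^1\pi_*f^*E\boxtimes\OO(-1)$, so the virtual classes differ by its Euler class. Pushing forward to $Y$ and restricting to $Y_0$ contributes the Euler class of the normal bundle $E\boxtimes\OO(-1)$.

Let $J^\eta$ be \eqref{J} with the insertion
$$
 \sum_j\eta^{e_\beta-j}\,c_j(\ev_0^*E-R\pi_*f^*E),\qquad e_\beta=-\int_\beta c_1(E).
$$
For $\beta\ne0$ this is the product of the two Euler classes, because $\ev_0^*E\oplus R^1\pi_*f^*E$ has rank $e_\beta$. For $\beta=0$ it is $1$, and the degree zero terms of \eqref{J} do commute with restriction. We obtain $I^\eta=J^\eta([zI^\eta-z]_+)$ modulo $\eta^{m+1}$. On both sides the coefficient of each $q^\beta$ is a polynomial in $\eta$ which does not depend on $m$. Hence the identity holds with $\eta$ an indeterminate.

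Now substitute $\eta=u^{-1}$ and $q^\beta\mapsto u^{e_\beta}q^\beta$. Then $J^\eta$ becomes $J^E$. The double product in $I^\eta$ has $e_{[\lambda]}$ factors, so by \eqref{gamma} it becomes
$$
 \prod_\sigma\ \prod_{\sigma(\lambda)<k\le0}\big(1+u(\sigma+kz)\big)=\exp\sum_\sigma\big(\omega(\sigma+\sigma(\lambda)z)-\omega(\sigma)\big).
$$
The resulting series lies on $\LL^E$. Multiply it by the exponential of the invariant element $\sum_\sigma\omega(\sigma)=\sum_jw_j\ch_j(E)$ and apply Theorem \ref{qrr}.
\end{proof}

\begin{prop}\label{bigI}
For all $\phi_1,\dots,\phi_n\in A$, the series $I[e^{F/z}]$ lies on $\LL$.
\end{prop}

\begin{proof}
For a sequence $e=(e_j)$ with $e_j\in A^j$, put $\bff_e=I[\exp\sum_jw_je_j]$. As $w_j$ is divisible by $u^{\max(1,j-1)}$, the coefficient of $q^\beta u^k$ in $\bff_e-J([z\bff_e-z]_+)$ is a polynomial function of $(e_0,\dots,e_{k+1})\in A/A^{>k+1}$. By Lemma \ref{twist}, it vanishes on the Chern characters of negative representations.

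These Chern characters span $A/A^{>k+1}$. Indeed, exponentials of characters of $T$ span $C/C^{>k+1}$, so taking invariants shows that the Chern characters of finitely many representations of $G$ span $A/A^{>k+1}$. A common twist makes them negative, and multiplies their Chern characters by a unit. The Chern characters of negative representations are also closed under addition, so they are Zariski dense. Consequently $\bff_e$ satisfies \eqref{crit} identically in $e$.

Suppose first that each $\phi_k$ is homogeneous of degree $j_k\ge2$. Taking $e=\sum_kv_k\phi_k$ with indeterminates $v_k$, we find that $I[\exp\sum_kv_kw_{j_k}\phi_k]$ lies on $\LL$ over $\Lambda[[u,v]]$. For $j\ge2$ we can write $w_j=c_ju^{j-1}z^{-1}y_j(uz)$, with $c_j\in\Q^\times$ and a power series $y_j$ with constant term $1$. So our series is the image of
$$
 I\Big[\exp\Big(z^{-1}\sum_ks_k\,y_{j_k}(uz)\,\phi_k\Big)\Big]
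$$
under the injective homomorphism $\Lambda[[u,s]]\to\Lambda[[u,v]]$ with $s_k\mapsto c_{j_k}u^{j_k-1}v_k$. The displayed series therefore lies on $\LL$. Setting $u=0$ gives $I[e^{F/z}]\in\LL$.

Next, let $\phi\in A$ have degree at most one. The constant $\partial_\lambda\phi$ depends only on $[\lambda]$. The series $I[e^{s\phi/z}g]$ arises from $I[g]$ by substituting $q^{[\lambda]}\mapsto q^{[\lambda]}e^{s\partial_\lambda\phi}$ and multiplying by $e^{s\Phi(\phi)/z}$. This operation preserves $\LL$, by the string and divisor equations. The proposition thus holds for homogeneous $\phi_k$ of any degree. In general, we give each homogeneous component of each $\phi_k$ its own variable and then identify variables.
\end{proof}

\subsection{The presentation}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{bigI} and Theorem \ref{cone}, we have $I[e^{F/z}]=S_\tau(P)$ for a unique pair $(\tau,P)$. For $g\in\hat A\{z\}$ put
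$$
 K(g)=S_\tau^{-1}\,I[ge^{F/z}].
$$
Let $\phi',\phi''\in A$. Adjoin variables $s',s''$, and write in the same way
$$
 I\big[e^{(F+s'\phi'+s''\phi'')/z}\big]=S_{\tilde\tau}(\tilde P).
$$
At $s'=s''=0$, the pair $(\tilde\tau,\tilde P)$ restricts to $(\tau,P)$. By Theorem \ref{cone}, we have
$$
 z\partial_{s'}\circ S_{\tilde\tau}=S_{\tilde\tau}\circ\big(z\partial_{s'}+(\partial_{s'}\tilde\tau)*_{\tilde\tau}\big),
$$
and similarly for $s''$. Apply one or both of these operators, and set $s'=s''=0$. We find that $K(\phi')\in\hat H\{z\}$, and that
\begin{equation}\label{Kz}
 K(\phi')\equiv\tau'*_\tau P,\qquad K(\phi'')\equiv\tau''*_\tau P,\qquad K(\phi'\phi'')\equiv\tau'*_\tau\tau''*_\tau P
\end{equation}
modulo $z$. Here $\tau',\tau''\in\hat H$ are the two partial derivatives of $\tilde\tau$ at $s'=s''=0$.

By linearity and continuity, $K$ maps all of $\hat A\{z\}$ into $\hat H\{z\}$. The element $P|_{z=0}$ is congruent to $1$ modulo $\fm$, so it is a unit for $*_\tau$. Define $\Phi_F:\hat A\to\hat H$ by
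$$
 \Phi_F(g)*_\tau P|_{z=0}=K(g)|_{z=0}.
$$
This map is $B$-linear, continuous and unital. By \eqref{Kz} it is multiplicative on $A$, hence on $\hat A$. The same computation with $s_k$ in place of $s'$ gives $\Phi_F(\phi_k)=\partial\tau/\partial s_k$.

Modulo $q$ we have $I[ge^{F/z}]\equiv\Phi(g)e^{\Phi(F)/z}$ and $S_\tau\equiv e^{\tau/z}$. It follows that $\tau\equiv\Phi(F)$, $P\equiv1$ and $\Phi_F\equiv\Phi$. In particular, $\Phi_F$ is onto by Nakayama's lemma.

Let $b\in N_+$ and $h\in C$, and take $g$ from Proposition \ref{diff}. Then $K(g)=0$. As $K$ is linear over $B[z]$ and takes values in $\hat H\{z\}$, setting $z=0$ gives $\Phi_F(p(hr_b))=0$. Letting $h$ run through the dual basis, we conclude that
\begin{equation}\label{allb}
 \text{the coefficients of $r_b$ lie in $\ker\Phi_F$ for every $b\in N_+$.}
\end{equation}
In particular, $\Phi_F$ induces a surjection $\hat A/\fa_F\to\hat H$.

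The ring $\hat A$ is noetherian and $\fm$-adically complete, and hence so is $\hat A/\fa_F$. The reduction of the latter modulo $\fm$ is $A/\fa$, which is isomorphic to $H$ by Theorem \ref{classical}. Therefore $\hat A/\fa_F$ is generated as a $B$-module by $\dim H$ elements. A surjection from such a module onto a free module of rank $\dim H$ is bijective.

Finally, if the $\Phi(\phi_k)$ form a basis, then $s\mapsto\tau$ is a linear isomorphism modulo $q$, and so it is invertible.
\end{proof}

\begin{rem*}
The generators $\Phi_F(x_{i,\nu})$ agree with the Chern classes $c_\nu(U_i)$ modulo $q$. Their corrections and $\tau$ can be computed to any order without knowing a Gromov--Witten invariant. Let $g$ run through lifts of a basis of $H$. The identities $I[ge^{F/z}]=S_\tau K(g)$ factor an explicit matrix into one of the form $\id+O(z^{-1})$ and one without negative powers of $z$. This determines both factors order by order in $\fm$, and $\tau$ is the coefficient of $z^{-1}$ in $S_\tau(1)$. If the $\Phi(\phi_k)$ form a basis, specializing $s$ to the solution of $\tau(s)=0$ presents the small quantum cohomology for any $\theta$.
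\end{rem*}

\subsection{Generic semisimplicity}

The big quantum cohomology is called \textbf{generically semisimple} if it becomes a product of fields over the fraction field of its coefficient ring. Equivalently, the discriminant of its trace form is non-zero. This condition is not affected by enlarging the Novikov ring.

\begin{thm}\label{ss}
The big quantum cohomology of $M^\theta(Q,d)$ is generically semisimple.
\end{thm}

The idea is that of Sard's lemma, as in the toric case \cite{Iri07}. The relations are critical point equations for the effective potential of a gauge theory (cf.\ \cite{Wit}), perturbed by $F$. Acyclicity keeps the solutions away from the hyperplanes $\rho=0$. We also have to show that they avoid $\Delta=0$.

\begin{proof}
Let the $\phi_k$ be the power sums $\sum_\nu t_{i,\nu}^j$ with $i\in Q_0$ and $1\le j\le d_i$. Let $\KK$ be an algebraic closure of the fraction field of $B$. By Theorem \ref{main}, the discriminant of $\hat A/\fa_F$ is a specialization of that of the big quantum cohomology. As $\hat C$ is free over $\hat A$, it suffices to show that the finite $\KK$-algebra
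$$
 D=(\hat C/\fa_F\hat C)\otimes_B\KK
$$
is reduced. A point of $D$ is a $B$-algebra homomorphism $\xi:\hat C\to\KK$ which kills $\fa_F$. On $C$ it is the evaluation at some $\bar t\in N_\KK:=N\otimes\KK$. We show that the tangent space of $D$ at $\xi$ is zero.

\smallskip
\emph{Step 1: Derivations.} Let $\fp=\ker\xi$, and regard $\KK$ as a $\hat C$-module through $\xi$. Since $\hat C$ is noetherian and $\hat C/\fp$ is finite over $B$, the module $\hat C/\fp^2$ is finite over $B$. By Nakayama's lemma it is generated by the image of $C$. A $B$-linear derivation $\hat C\to\KK$ kills $\fp^2$, so it is determined by its values on $C$. It therefore equals $\xi\partial_v$ for some $v\in N_\KK$, where $v\mapsto\xi\partial_v$ is extended $\KK$-linearly from $N$.

Extend $\partial/\partial s_k$ to $\KK$ and put $v_k=\partial\bar t/\partial s_k\in N_\KK$. The difference $\frac{\partial}{\partial s_k}\circ\xi-\xi\circ\frac{\partial}{\partial s_k}$ is a $B$-linear derivation, so we obtain the chain rule
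\begin{equation}\label{chain}
 \frac{\partial}{\partial s_k}\circ\xi=\xi\circ\frac{\partial}{\partial s_k}+\xi\partial_{v_k}.
\end{equation}

\emph{Step 2: The Hessian.} Call $b\in N$ positive if $\rho(b)>0$ for all $\rho$. Positive elements exist because $Q$ is acyclic. They are the lattice points of an open cone, so they span $N_\KK$. They are effective, and hence lie in $N_+$. For positive $b$, Theorem \ref{main} and \eqref{allb} give $r_b\in\fa_F\hat C$. Thus
$$
 \kappa_b:=\prod_\rho\rho(\bar t)^{\rho(b)}=\epsilon(b)\,q^{[b]}\,\xi(e^{\partial_bF})\ne0 .
$$
So no $\rho(\bar t)$ vanishes, and we may define a symmetric bilinear form on $N_\KK$ by
$$
 \Hess(v,v')=\sum_\rho\frac{\rho(v)\rho(v')}{\rho(\bar t)}-\sum_ks_k\,(\partial_v\partial_{v'}\phi_k)(\bar t).
$$
For positive $b$ we compute
\begin{equation}\label{hess}
 \xi\partial_v(r_b)=\kappa_b\Hess(v,b),\qquad \xi\Big(\frac{\partial r_b}{\partial s_k}\Big)=-\kappa_b\,(\partial_b\phi_k)(\bar t).
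\end{equation}
Apply \eqref{chain} to these $r_b$. As $\xi(r_b)=0$ and the positive elements span $N_\KK$, we get
\begin{equation}\label{move}
 \Hess(v_k,v)=(\partial_v\phi_k)(\bar t)\qquad\text{for all }v\in N_\KK .
\end{equation}

\emph{Step 3: Non-degeneracy on a subspace.} Let $N^0\subseteq N_\KK$ consist of all $v$ with $v_{i,\mu}=v_{i,\nu}$ whenever $\bar t_{i,\mu}=\bar t_{i,\nu}$. It contains every $v_k$. Suppose that $v\in N^0$ is orthogonal to $N^0$. Then \eqref{move} gives $\sum_\nu\bar t_{i,\nu}^{\,j-1}v_{i,\nu}=0$ for all $i$ and $1\le j\le d_i$. Collect the terms with equal $\bar t_{i,\nu}$. The Vandermonde determinant then shows that $v=0$. So $\Hess$ is non-degenerate on $N^0$.

\smallskip
\emph{Step 4: We have $N^0=N_\KK$.} Assume that $\bar t_{i,\mu}=\bar t_{i,\nu}$ with $\mu\ne\nu$. Let $\delta\in N$ have the entry $1$ at $(i,\mu)$, the entry $-1$ at $(i,\nu)$, and zeros elsewhere. For $g\in\hat A$, the element $\partial_\delta g$ changes sign when $t_{i,\mu}$ and $t_{i,\nu}$ are exchanged, so it is divisible by $t_{i,\mu}-t_{i,\nu}$. Hence $\xi\partial_\delta$ kills $\hat A$, and by the Leibniz rule it kills $\fa_F\hat C$. By \eqref{hess} we have $\Hess(\delta,\cdot)=0$. In particular,
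\begin{equation}\label{wall}
 \sum_\rho\frac{\rho(\delta)^2}{\rho(\bar t)}=\sum_ks_k\,(\partial_\delta^2\phi_k)(\bar t).
\end{equation}
Choose a polynomial $y$ over $\KK$ with $y(0)=0$ whose derivative $y'$ has as its roots exactly the distinct values among $\bar t_{i,1},\dots,\bar t_{i,d_i}$, each with multiplicity one. There are fewer than $d_i$ such values, so $\deg y\le d_i$. Therefore
$$
 \phi:=y(t_{i,1})+\dots+y(t_{i,d_i})=\sum_kc_k\phi_k
$$
for suitable $c_k\in\KK$. All first derivatives of $\phi$ vanish at $\bar t$. By \eqref{move} and Step 3, we get $\sum_kc_kv_k=0$. This says that the derivation $\sum_kc_k\,\partial/\partial s_k$ of $\KK$ kills the coordinates of $\bar t$. Applying it to \eqref{wall} gives
$$
 0=(\partial_\delta^2\phi)(\bar t)=2y''(\bar t_{i,\mu}).
$$
This is impossible, because the roots of $y'$ are simple.

\smallskip
By Steps 3 and 4, $\Hess$ is non-degenerate on $N_\KK$. By Step 1, a tangent vector of $D$ at $\xi$ is a derivation $\xi\partial_v$ which kills $\fa_F\hat C$. Then $\Hess(v,\cdot)=0$ by \eqref{hess}, and so $v=0$.
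\end{proof}

\section{Examples}

\subsection{The canonical stability condition}

Suppose that $\theta$ is the canonical stability condition, i.e.\ the determinant character of $R$. Then $\theta(\lambda)=\sum_\rho\rho(\lambda)$. As $c_1(M)=\Phi(\sum_\rho\rho)$, the variety $M$ is Fano (cf.\ \cite{FRS}). We grade by complex codimension, and put $\deg q^\beta=\theta(\beta)$ and $\deg z=1$. The small quantum cohomology $QH(M)$ is then a graded algebra over the monoid algebra $\Q[\Sigma]$.

\begin{cor}\label{fano}
There is an isomorphism of graded $\Q[\Sigma]$-algebras $(A\otimes\Q[\Sigma])/\fa_q\cong QH(M)$, where $\fa_q$ is generated by the coefficients of the polynomials
$$
 f^{d'}-(-1)^{\sum_id'_i(d_i-d'_i)}\,q^{d-d'}g^{d'}.
$$
Here $d'$ runs through any set of forbidden vectors whose classical relations generate $\fa$. The generator $x_{i,\nu}$ maps to $c_\nu(U_i)$ modulo $q$. It maps to $c_\nu(U_i)$ exactly if $\nu<-\theta(d')$ for all forbidden $d'$, or more generally if $I[x_{i,\nu}]=c_\nu(U_i)+O(z^{-1})$.
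\end{cor}

\begin{proof}
Take $n=0$ in Theorem \ref{main}. The series $I[1]$ is homogeneous of degree zero, so $[zI[1]-z]_+=c\cdot1$ for some $c\in\Q[\Sigma]$ of degree one. Hence $I[1]=J(c\cdot1)$, which means that $\tau=c\cdot1$ and $P=1$. By the string equation, $*_\tau$ is the small quantum product. The maps $I$ and $S_\tau$ preserve degrees, and therefore so does $\Phi_F$. Passing to homogeneous elements gives the isomorphism.

If $I[x_{i,\nu}]=c_\nu(U_i)+O(z^{-1})$, then $K(x_{i,\nu})=c_\nu(U_i)$, because $S_\tau=\id+O(z^{-1})$ and $K(x_{i,\nu})$ has no negative powers of $z$. By homogeneity, this hypothesis holds under the stated bound on $\nu$.
\end{proof}

\subsection{Points on the projective line}

Let $Q$ have sources $1,\dots,m$ of dimension one, each with one arrow to a sink $0$ of dimension two, where $m=2r+1\ge5$. For the canonical stability condition, $M$ is the space of $m$ ordered points on $\PP^1$, of which at most $r$ coincide, modulo $\mathrm{PGL}_2$. Write $x_i$ for the variables at the sources and $y_1,y_2$ for those at the sink. Put $y=y_1+y_2$, and choose the linear relation $x_m=0$.

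By \cite[Section 4.2]{Fr}, two kinds of forbidden vectors suffice. These are the unit vectors $e_i$ at the sources, and the vectors $e_0+\sum_{i\in L}e_i$ for $L\subseteq\{1,\dots,m\}$ with $\sharp L=r+1$. Denote the corresponding monomials $q^{d-d'}$ by $q_i$ and $q_L$. They have degree two and one, respectively. The quantum forbidden polynomials are
$$
 (y_1-x_i)(y_2-x_i)-q_i\qquad\text{and}\qquad\prod_{i\in L}(y_2-x_i)+q_L\prod_{j\notin L}(y_1-x_j).
$$
The first one, for $i=m$, eliminates the generator $y_1y_2=q_m$.

Every $\lambda\in N_+$ with $\theta(\lambda)=1$ comes from a forbidden vector of the second kind, so $\Delta(t+\lambda z)\tilde I_\lambda=O(z^{-r})$. Together with homogeneity and $r\ge2$, this gives $I[\phi]=\Phi(\phi)+O(z^{-1})$ for $\phi\in A^1$. Thus the remaining generators need no correction.

\begin{cor}
With $x_i=c_1(U_i)$ and $y=c_1(U_0)$, the ring $QH(M)$ is the quotient of $\Q[\Sigma][x_1,\dots,x_{m-1},y]$ by the elements $x_i(x_i-y)-q_i+q_m$ for $i<m$ and, for all $L$ with $\sharp L=r+1$, by the two coefficients of the remainder of
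$$
 \prod_{i\in L}(X-x_i)+q_L\prod_{j\notin L}(y-X-x_j)
$$
on division by $X^2-yX+q_m$.
\end{cor}

For $m=5$, the space $M$ is the del Pezzo surface of degree five. At $q=1$ the relations have seven solutions. Two of them have all $x_i=0$ and $y^2=y+1$. Four have $y=-1$, one $x_i=-1$ and the other $x_j=0$. The last one is $y=x_1=\dots=x_4=1$. So quantum multiplication by $c_1(M)=5y-2\sum_ix_i$ has the simple eigenvalues $(5\pm5\sqrt5)/2$ and the eigenvalue $-3$ with multiplicity five.

\subsection{Kronecker moduli spaces}

Let $Q$ have $r$ arrows from one source to one sink, and let $d=(m,n)$ be coprime, with $M=N(r;m,n)$ non-empty. Write $t_1,\dots,t_m$ and $y_1,\dots,y_n$ for the variables at the source and at the sink. We have $\Q[\Sigma]=\Q[q]$ with $\deg q=r$, and $q^{d-d'}=q^{nm'-mn'}$ for $d'=(m',n')$. By \cite[Section 4.3]{Fr}, the vectors with $1\le m'\le m$ and $n'=\lceil nm'/m\rceil-1$ suffice.

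\begin{cor}
The ring $QH(N(r;m,n))$ is the quotient of $A[q]$ by the coefficients of the $m$ polynomials
$$
 \prod_{i\le m'}\prod_{j>n'}(y_j-t_i)^r-(-1)^{m'(m-m')+n'(n-n')}\,q^{nm'-mn'}\prod_{i>m'}\prod_{j\le n'}(y_j-t_i)^r .
$$
If $r>\max\{m,n\}$, the generators are the Chern classes of the universal bundles.
\end{cor}

For $m=1$ and the linear relation $t_1=0$, the only polynomial is $y_n^r-(-1)^{n-1}q$. This is the familiar description of the quantum cohomology of a Grassmannian \cite{Wit,ST}. For $d=(2,3)$, the two polynomials are
$$
 (y_2-t_1)^r(y_3-t_1)^r+q\,(y_1-t_2)^r\qquad\text{and}\qquad(y_3-t_1)^r(y_3-t_2)^r-q^2 .
$$
Some Kronecker moduli spaces have non-semisimple small quantum cohomology \cite[Appendix]{BGLLRX}. By the proof of Theorem \ref{ss}, the factors $e^{\partial_{d'}F}$, with $F$ a generic combination of power sums, always make the ring semisimple.

\end{document}
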